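\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Surfaces with Zariski dense orbits]{Surfaces with Zariski dense orbits under cohomologically hyperbolic maps}
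\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Zariski dense orbit conjecture for all cohomologically hyperbolic rational self-maps, in every dimension, over every algebraically closed field of characteristic $0$ and transcendence degree at least $2$. For such a map defined over $\Qbar$, we show that some subvariety of dimension at most $2$, defined over $\Qbar$, has a Zariski dense orbit. The proof carries formal vector fields along a chain of curves. It applies to every map for which periodic subvarieties in general position have no nonconstant invariant rational function.
\end{abstract}

\maketitle

\section{Introduction}

The following conjecture is due to Amerik, Bogomolov and Rovinsky \cite{ABR} and to Medvedev and Scanlon \cite{MS}. It extends a conjecture of Zhang \cite{Zhang} on polarized endomorphisms.

\begin{conjecture}\label{conj}
Let $X$ be a variety over an algebraically closed field $K$ of characteristic $0$, and let $f:X\dra X$ be a dominant rational map which preserves no nonconstant rational function. Then some point of $X(K)$ has a well-defined, Zariski dense orbit.
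\end{conjecture}

The conjecture holds when $K$ is uncountable \cite{AC,BGR}. Over a countable field the proper invariant subvarieties, whose degrees need not be bounded, might cover $X(K)$. Here the known cases include coordinatewise polynomial maps \cite{MS}, endomorphisms of smooth projective surfaces \cite{Xie-surfaces}, and birational maps over $\Qbar$ whose third dynamical degree is smaller than the first \cite{MX}.

For a map defined over an algebraically closed field $k$, Xie \cite[Question~4.4]{Xie-remarks} asked for the least transcendence degree of an extension of $k$ over which a dense orbit appears. The generic point of $X$ shows that $\dim X$ is enough. Bell, Ghioca and Tucker \cite[Theorem~1.3]{BGT} found, for automorphisms over $\Qbar$ as in Conjecture~\ref{conj}, a subvariety of codimension $2$ with dense orbit; this lowers the bound to $\dim X-2$. In this paper we obtain the bound $2$, independently of the dimension, for a large class of maps.

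Let $n=\dim X\ge1$, and let $\lambda_0(f),\dots,\lambda_n(f)$ be the dynamical degrees of $f$ (see \cite{DS,Dang}). The map $f$ is \emph{cohomologically hyperbolic} if one of these numbers is strictly larger than all the others. Examples are polarized endomorphisms, birational maps of surfaces with $\lambda_1>1$, automorphisms of projective hyperk\"ahler manifolds of positive entropy \cite{Oguiso}, and products of any of these. Such a map preserves no nonconstant rational function.

\begin{theorem}\label{main}
Let $K$ be an algebraically closed field of characteristic $0$ whose transcendence degree over $\Q$ is at least $2$. Let $f$ be a cohomologically hyperbolic dominant rational self-map of a variety $X$ over $K$. Then some point of $X(K)$ has a well-defined, Zariski dense orbit.
\end{theorem}

Nothing is assumed about the field of definition of $f$, which may use all the transcendence degree of $K$. Over the remaining fields we can replace ``codimension $2$'' by ``dimension $2$'' in the theorem of Bell, Ghioca and Tucker. By the orbit of a subvariety we mean the orbit of its generic point.

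\begin{theorem}\label{surface}
Let $k$ be any algebraically closed field of characteristic $0$, for instance $\Qbar$. Let $f$ be a cohomologically hyperbolic dominant rational self-map of a variety $X$ over $k$. Then there is a subvariety of $X$ of dimension at most $2$, defined over $k$, whose orbit is well defined and Zariski dense.
\end{theorem}

An orbit is defined over any field of definition for the map and the initial point. Hence Theorem~\ref{main} has the following consequence for potential density.

\begin{cor}
Let $X$ be a geometrically integral variety over a finitely generated field $F$ of characteristic $0$ and transcendence degree at least $2$. If $X_{\overline F}$ has a cohomologically hyperbolic self-map, then $X(F')$ is Zariski dense for some finite extension $F'$ of $F$.
\end{cor}

Hyperbolicity is used only to exclude a certain kind of periodic subvariety.

\begin{definition}
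Let $U$ be a dense open set on which $f$ is regular. A subvariety $W$ is \emph{periodic in $U$} if the forward orbit of its generic point stays in $U$ and returns to that point. It is \emph{fibered} if, in addition, some iterate of $f$ which fixes $W$ preserves a nonconstant rational function on $W$.
\end{definition}

\begin{theorem}\label{criterion}
Let $f$ be a dominant rational self-map of a variety $X$ over an algebraically closed field $k$ of characteristic $0$. Suppose that, for some $U$, no subvariety periodic in $U$ is fibered. Then some subvariety of dimension at most $2$, defined over $k$, has a well-defined, Zariski dense orbit. Moreover, Conjecture~\ref{conj} holds for $f$ over every algebraically closed extension of $k$ of transcendence degree at least $2$.
\end{theorem}

We do not prove Conjecture~\ref{conj} for points over $\Qbar$ or $\overline{\Q(t)}$, nor for all maps; see Section~\ref{questions}.

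The difficulty is that the orbit closure $Z$ of a surface has a degree and singularities over which we have no control, and it is known only after the surface has been chosen. We get around this as follows. Let $Y$ be a curve whose orbit closure has no nonconstant invariant function. We show that there is a single system of formal coordinates along $Y$ in which \emph{every} invariant subvariety containing $Y$ has constant equations. This system is regular at all but finitely many points of $Y$ in a fixed $p$-adic polydisc. With it, $r$ independent formal vector fields tangent to a branch of $Z$ at one point of $Y$ produce $r+1$ such fields at another point. The new fields do not depend on $Z$. After a chain of $n$ curves we have $n$ independent fields, and so $Z=X$. The surface serves to keep the whole chain on one sheet of the normalization of $Z$.

Several ingredients come from earlier work. The polydisc is that of \cite{Bell,BGT-etale,Amerik,Poonen}, and its use for subvarieties follows \cite{BGT}. Our coordinate systems are sections of the Picard--Vessiot torsors \cite{vdPS} of the higher variational equations of $f$; discrete variational equations along invariant curves were studied by Casale and Roques \cite{CR}. Their regularity rests on Cantat's finiteness theorem for invariant hypersurfaces \cite{Cantat,BMT}. The inequality by which we exclude fibered subvarieties is a case of the recursive inequalities of Xie \cite{Xie-rec}.

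Section~\ref{padic} collects the $p$-adic facts that we need. The coordinate systems are constructed in Section~\ref{frames} and applied to vector fields in Section~\ref{transport}. In Section~\ref{surfaces} we prove a version of Theorem~\ref{criterion} for families. In Section~\ref{hyperbolic} we check its hypothesis for cohomologically hyperbolic maps and deduce Theorems~\ref{main} and~\ref{surface}. Section~\ref{questions} lists what remains open. Varieties are irreducible and reduced throughout.

\section{Nonarchimedean analysis}\label{padic}

Until the end of the proof of Theorem~\ref{family}, $k$ is a countable algebraically closed field of characteristic $0$, $U$ is a smooth affine variety over $k$, and $f:U\dra U$ is dominant.

\subsection{An invariant polydisc}

The following statement is well known.

\begin{proposition}\label{disc}
There are a prime $p$, an embedding $k\subset\C_p$, an integer $m\ge1$ and an affinoid polydisc $\Omega$, open in $U(\C_p)$, with the following properties.
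\begin{enumerate}
\item[(i)] The orbit of each point of $\Omega$ is well defined in $U$, and $f$ is \'etale along it.
\item[(ii)] There is a map $\Phi:\Z_p\times\Omega\to\Omega$, given by power series which converge on the closed unit polydisc in all variables, such that $\Phi(j,x)=f^{mj}(x)$ for all integers $j\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a dense open $U'\subset U$ on which $f$ is an \'etale morphism to $U$. Spread this out to an \'etale morphism of smooth schemes with geometrically irreducible fibers over a finitely generated subring of $k$. By \cite[Lemma~3.1]{Bell} this ring embeds in $\Z_p$ for some odd $p$, and the embedding extends to $k\to\C_p$. By Hrushovski's theorem, in the form of \cite[Corollary~2]{Amerik}, the reduction of $f$ has a periodic point over a finite field whose orbit lies in the reduction of $U'$.

Lift this point to a point $x_0$ over an unramified extension of $\Z_p$, and let $\Omega$ consist of the $\C_p$-points congruent to $x_0$ modulo $p$. In rescaled coordinates the first return map of $\Omega$ is given by integral convergent power series which reduce modulo $p$ to an invertible affine map; see \cite[Proposition~2.2]{BGT-etale}. An iterate is therefore the identity modulo $p$, and \cite[Theorem~1]{Poonen} provides $\Phi$.
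\end{proof}

We fix these data and write $\K=\C_p$ and $\sigma=f^m$. By continuity $\Phi$ is an action of $\Z_p$, so $\sigma$ is a homeomorphism of $\Omega$.

\subsection{Stable subvarieties}

A Zariski closed set $V\subset U_\K$, with its reduced structure, is \emph{stable} if $\sigma(V\cap\Omega)\subset V$. We use freely that a nonempty $p$-adic open subset of a variety over $\K$ is Zariski dense.

\begin{lemma}\label{stable}
\begin{enumerate}
\item[(a)] For $x\in\Omega$, the Zariski closure of $\{\sigma^j(x):j\ge j_0\}$ is irreducible, is independent of $j_0$, and contains $\Phi(\Z_p,x)$.
\item[(b)] If $V$ is stable and $x\in V\cap\Omega$, then $\sigma^{-1}(V)=V$ as schemes near $x$. In particular $\Sing V$ is stable.
\item[(c)] The irreducible components of a stable set are stable. If one of them meets $\Omega$, then $\sigma$ fixes its generic point.
\item[(d)] Let $Y$ be a subvariety meeting $\Omega$. The smallest stable set $\langle Y\rangle$ containing $Y$ is irreducible. It is the closure of the $\sigma$-orbit of $Y$, and it is defined over $k$ if $Y$ is.
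\end{enumerate}
\end{lemma}

\begin{proof}
For $h\in\K[U]$, the function $\tau\mapsto h(\Phi(\tau,x))$ is a convergent power series on $\Z_p$. It vanishes identically or has finitely many zeros. This gives (a).

If $V$ is stable, then (a) shows that $V\cap\Omega$ is preserved by $\Phi(-1,\cdot)$. So $\sigma^{-1}(V)$ and $V$ have the same points in $\Omega$, and hence the same components through $x$. Both are reduced near $x$, as $\sigma$ is \'etale there. This proves (b).

Let $V_1$ be a component of $V$ meeting $\Omega$. The points of $V_1\cap\Omega$ on no other component are Zariski dense in $V_1$. By (a) their orbits lie in $V_1$. Thus $V_1$ is stable, and $\sigma|_{V_1}$ is dominant because $\sigma$ is \'etale on $\Omega$. This proves (c). Finally, the closure of $\bigcup_j\sigma^j(Y\cap\Omega)$ is the smallest stable set containing $Y$, and it is irreducible by (c).
\end{proof}

The next lemma is the usual Casoratian argument.

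\begin{lemma}\label{generic}
Let $Y$ be a curve over $k$ meeting $\Omega$, and let $W=\langle Y\rangle$. Suppose that $\sigma$ fixes no element of $k(W)\setminus k$. Then the $\sigma$-orbit of any $\xi\in(Y\cap\Omega)\setminus Y(k)$ is Zariski dense in $W_\K$.
\end{lemma}

\begin{proof}
The point $\xi$ is generic on $Y$ over $k$, so its orbit is dense in $W$ for the $k$-Zariski topology. Suppose that it is not dense in $W_\K$. Then a nontrivial $\K$-linear combination of $k$-linearly independent functions $h_1,\dots,h_l\in k[W]$ vanishes on it. Each $l\times l$ minor of the matrix $(h_i\circ\sigma^j)_{j\ge0,\,i}$ then vanishes on the orbit, and so is zero in $k(W)$.

Let $N_e\subset k(W)^l$ be the space of solutions of $\sum_i a_i\,(h_i\circ\sigma^j)=0$ for all $j\ge e$. We have $0\ne N_0\subset N_1$. Also $N_1$ is spanned by $\sigma^*N_0$, and has the same dimension as $N_0$. Thus $N_0=N_1$, and $\sigma^*$ fixes the reduced echelon basis of $N_0$. This basis therefore has entries in $k$, which contradicts the independence of the $h_i$.
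\end{proof}

\section{Formal coordinates along a curve}\label{frames}

We now assume that $\dim U=n+2$, and that we are given an \'etale map
\[
c=(c_1,\dots,c_n,t_1,t_2):U\longrightarrow\bA^{n+2}
\]
over $k$, with $t_1$ and $t_2$ invariant under $f$. The functions $t_1,t_2$ will be the parameters of a family.

Let $z=(z_1,\dots,z_{n+2})$. For a $\K$-algebra $R$ and $x\in U(R)$, there is a unique homomorphism $\iota_x:\K[U]\to R[[z]]$ which lifts evaluation at $x$ and sends $c$ to $c(x)+z$. When $R$ is a field it identifies the completed local ring of $U_R$ at $x$ with $R[[z]]$. For a closed set $Z\subset U_\K$ with ideal $I_Z$, we write $I_x(Z)$ for the ideal of $R[[z]]$ generated by $\iota_x(I_Z)$.

Let $\Gamma(R)$ be the group, under composition, of tuples
\[
g=(g_1,\dots,g_n,z_{n+1},z_{n+2})
\]
of series in $R[[z]]$ with no constant term and with invertible linear part. We write $g^*h=h\circ g$. Discarding terms of degree greater than $N$ gives a linear algebraic group $\Gamma_N$. The kernel of $\Gamma_N\to\Gamma_1$ is unipotent.

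Where $\sigma$ is defined and \'etale, set $J(x)=\iota_x(c\circ\sigma)-c(\sigma(x))$. This is an element of $\Gamma$, and
\[
\iota_x(h\circ\sigma)=J(x)^*\iota_{\sigma(x)}(h).
\]
Put $J^{(j)}(x)=J(\sigma^{j-1}(x))\circ\cdots\circ J(x)$. By Lemma~\ref{stable}(b),
\begin{equation}\label{invariance}
J^{(j)}(x)^*I_{\sigma^j(x)}(Z)=I_x(Z)\qquad\text{for $Z$ stable and $x\in Z\cap\Omega$.}
\end{equation}

We call a closed smooth curve $Y\subset U$, defined over $k$, \emph{admissible} if it meets $\Omega$, if $t_1$ and $t_2$ are constant on it, and if $\sigma$ fixes no nonconstant rational function on $\langle Y\rangle$.

\begin{proposition}\label{constant}
Let $Y$ be admissible, and fix $\xi\in(Y\cap\Omega)\setminus Y(k)$. Let $\eta$ be the generic point of $Y_\K$, and let $E_0$ be an algebraic closure of $\K(Y)$. For all but finitely many $y'\in Y\cap\Omega$ the following holds. Let $O\subset E_0$ be a henselization of the local ring of $Y_\K$ at $y'$. Then there is $g\in\Gamma(O)$ such that
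\[
g^*I_\eta(Z)=I_\xi(Z)\,E_0[[z]]
\]
for every stable set $Z$ containing $Y$.
\end{proposition}

\begin{proof}
We work over $\K$, and put $W=\langle Y\rangle$. By Lemma~\ref{generic} the orbit of $\xi$ is dense in $W$. In particular $\sigma$ fixes no nonconstant element of $\K(W)$.

\smallskip
\emph{Step 1: a tower of torsors.}
Let $J_N$ be the image of $J$ in $\Gamma_N$. The rational map
\[
(x,\gamma)\longmapsto(\sigma(x),J_N(x)\gamma)
\]
of $W\times\Gamma_N$ commutes with right multiplication by $\Gamma_N$. Let $P_N$ be the Zariski closure of the orbit $\{(\sigma^j(\xi),J_N^{(j)}(\xi))\}_{j\ge0}$ of $(\xi,1)$. The coordinates of these points are Taylor coefficients of $c\circ\Phi(j,\cdot)$ at $\xi$, so they are convergent power series in $j$. As in Lemma~\ref{stable}(a), $P_N$ is irreducible and is the closure of every tail of the orbit.

Let $G_N=\{\gamma\in\Gamma_N:P_N\gamma=P_N\}$, a closed subgroup. Suppose that $(\sigma^j(\xi),J_N^{(j)}(\xi)\gamma)\in P_N$. The forward orbit of this point lies in $P_N$ and is dense in $P_N\gamma$, so $\gamma\in G_N$. Hence the closed subvariety $P_N/G_N$ of $W\times(\Gamma_N/G_N)$ has exactly one point over each $\sigma^j(\xi)$. These points are dense in $W$, so $P_N/G_N$ is the graph of a rational map
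\[
s_N:W\dra\Gamma_N/G_N.
\]
It satisfies
\begin{equation}\label{functional}
s_N\circ\sigma=J_N\cdot s_N,
\end{equation}
since this holds on a dense set. Over the domain $W_N$ of $s_N$, the variety $P_N$ is the $G_N$-torsor $\{(x,\gamma):\gamma G_N=s_N(x)\}$.

The projection $P_{N+1}\to P_N$ is dominant, so the image $G'$ of $G_{N+1}$ in $\Gamma_N$ lies in $G_N$. Over $W_{N+1}$ the image of $P_{N+1}$ is a closed subset whose fibers are cosets of $G'$. It is dense in $P_N$, so $G'=G_N$. It follows that $s_{N+1}$ lifts $s_N$ and that $W_{N+1}\subset W_N$. Over $W_{N+1}$ the map $P_{N+1}\to P_N$ is a torsor under the kernel of $G_{N+1}\to G_N$. In particular it is smooth and surjective.

\smallskip
\emph{Step 2: new singularities occur only along divisors.}
Let $B_N=\Sing W\cup(W\setminus W_N)$. By \eqref{functional} and Lemma~\ref{stable}(b), this proper closed subset of $W$ is stable. So it does not contain $\xi$, and it meets $Y$ in a finite set.

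Let $R_N$ be the kernel of $\Gamma_N\to\Gamma_1$. Since $G_N$ maps onto $G_1$, the morphism $\Gamma_N/G_N\to\Gamma_1/G_1$ is a homogeneous fibration with fiber $R_N/(R_N\cap G_N)$. This fiber is affine because $R_N$ is unipotent. By descent the morphism is affine. So over the smooth variety $W\setminus B_1$, the map $s_N$ is a rational section of an affine morphism. Locally it is given by a tuple of rational functions, and it fails to be regular exactly along their polar divisors. Therefore
\[
B_N=B_1\cup\bigcup_{\Delta\in\cD_N}\Delta,
\]
where $\cD_N$ is the finite set of prime divisors of $W$ contained in $B_N$.

\smallskip
\emph{Step 3: only finitely many members of $\bigcup_N\cD_N$ meet $\Omega$.}
Choose dense smooth open sets $V',V\subset W$ such that $\sigma:U\dra U$ is defined and \'etale at the points of $V'$, and such that $\sigma:V'\to V$ is finite \'etale. For a prime divisor meeting $V$, call the closures of the components of its preimage in $V'$ its \emph{predecessors}. There is at least one. By \eqref{functional}, the predecessors of a member of $\cD_N$ belong to $\cD_N$.

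Let $\Delta\in\cD_N$ meet $\Omega$. It is a component of $B_N$, so $\sigma$ fixes its generic point by Lemma~\ref{stable}(c). Let $T\subset\cD_N$ be the finite set consisting of $\Delta$ and all its iterated predecessors.

Suppose that some $\Delta'\in T$ does not meet $V$. The orbit of the generic point of $\Delta'$ is eventually the generic point of $\Delta$, so $\Delta'$ determines $\Delta$. Only finitely many prime divisors miss $V$, and $V$ does not depend on $N$. So this case accounts for finitely many $\Delta$ in all.

Otherwise $\sigma$ maps $T$ onto itself, and hence bijectively. Every member of $T$ is eventually sent to $\Delta$, so $T=\{\Delta\}$. Thus $\Delta\cap V$ is totally invariant: it is its own proper transform under $\sigma:V\dra V$. By Cantat's theorem (\cite[Theorem~B]{Cantat}; see also \cite[Corollary~1.3]{BMT}), a dominant rational self-map with infinitely many totally invariant hypersurfaces preserves a nonconstant rational function. So there are finitely many such $\Delta$ as well.

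\smallskip
\emph{Step 4: conclusion.}
By Steps 2 and 3, all but finitely many $y'\in Y\cap\Omega$ lie outside every $B_N$. Fix such a point. The point $\eta$ comes from an $O$-point of $W$, which lies in every $W_N$. The ring $O$ is henselian with algebraically closed residue field, so $O$-points lift along smooth surjective morphisms. By Step 1 we obtain compatible points $(\eta,g_N)\in P_N(O)$. They define $g\in\Gamma(O)$.

Let $Z\supset Y$ be stable, so that $Z\supset W$. The condition
\[
\gamma^*\iota_x(I_Z)\subset I_\xi(Z)+(z)^{N+1}
\]
on $(x,\gamma)\in W\times\Gamma_N$ is closed. By \eqref{invariance} it holds on the orbit of $(\xi,1)$, and so on $P_N$. Hence $g^*I_\eta(Z)$ is contained in $I_\xi(Z)E_0[[z]]$ modulo $(z)^{N+1}$. The dimension of the image of $I_x(Z)$ modulo $(z)^{N+1}$ is the rank of a matrix of regular functions of $x$. Its value at $\eta$ is therefore at least its value at $\xi\in Y$. So the two ideals agree modulo $(z)^{N+1}$ for every $N$, and they are equal by Krull's theorem.
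\end{proof}

\section{Transport of vector fields}\label{transport}

Let $Z\subset U_\K$ be a closed subvariety, with normalization $\widetilde Z$. Let $E\supset\K$ be algebraically closed, and let $\tilde x\in\widetilde Z(E)$ lie over $x$. Define the \emph{branch} at $\tilde x$ to be
\[
\fp_{\tilde x}=\ker\bigl(E[[z]]=\widehat\cO_{U_E,x}\longrightarrow\widehat\cO_{\widetilde Z_E,\tilde x}\bigr).
\]
We use the following standard consequences of excellence \cite[7.8.3]{EGA}. The ideal $I_x(Z)$ is radical. Its minimal primes are the ideals $\fp_{\tilde x}$ with $\tilde x$ over $x$, and each has dimension $\dim Z$. The formation of $\fp_{\tilde x}$ commutes with algebraically closed extensions of $E$, by flatness.

Let $Y\subset Z$ be a smooth curve with a lift $Y\to\widetilde Z$. We denote the lift of a point of $Y$ by a tilde. For $y\in Y(\K)$ with local parameter $u$, expansion at $y$ turns the generic point $\eta$ into a $\K[[u]]$-point. Put $a(u)=c(\eta)-c(y)$, and define
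\[
T_y:\K[[z]]\longrightarrow\K[[u]][[z]],\qquad T_yh=h(a(u)+z).
\]
Then $\iota_\eta=T_y\circ\iota_y$, by the uniqueness of $\iota_\eta$.

\begin{lemma}\label{taylor}
Let $E$ be an algebraic closure of $\K((u))$. Then $T_y(\fp_{\tilde y})\subset\fp_{\tilde\eta}$ in $E[[z]]$.
\end{lemma}

\begin{proof}
Let $A$ be the completion of $\widetilde Z_{\K[[u]]}$ along the section $\tilde\eta$. It is a complete local ring, and the local homomorphism $\cO_{\widetilde Z,\tilde y}\to A$ extends to $\widehat\cO_{\widetilde Z,\tilde y}$. The same construction for $U$ gives $T_y$. By functoriality, $T_y(\fp_{\tilde y})$ maps to zero in $A$, and hence in $\widehat\cO_{\widetilde Z_E,\tilde\eta}$.
\end{proof}

A \emph{vertical field} over $E$ is a derivation $v=\sum_{i=1}^n b_i\,\partial/\partial z_i$ with $b_i\in E[[z]]$. Its \emph{value} is $v(0)=(b_i(0))\in E^n$. Conjugation by $\Gamma(E)$ preserves vertical fields. We say that $v$ is \emph{tangent} to an ideal $\fp$ if $v(\fp)\subset\fp$.

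If $\fp$ is a minimal prime of a radical ideal $I$, it suffices for this that $v$ send a set of generators of $I$ into $\fp$. Indeed, then $v(I)\subset\fp$. Given $h\in\fp$, choose $h'\notin\fp$ with $hh'\in I$. We get $h'v(h)=v(hh')-hv(h')\in\fp$, and so $v(h)\in\fp$.

\begin{proposition}\label{step}
Let $Y$ be admissible and let $y\in Y(k)$. Let $v_1,\dots,v_r$ be vertical fields over $\K$, with $r\ge0$. Suppose that their values, together with the image under $dc$ of a nonzero tangent vector to $Y$ at $y$, are linearly independent.

Then for all but finitely many $y'\in Y\cap\Omega$ there are vertical fields $v'_1,\dots,v'_{r+1}$ over $\K$, with linearly independent values, which have the following property. Let $Z\supset Y$ be any stable subvariety, and let $Y\to\widetilde Z$ be any lift. If all the $v_i$ are tangent to $\fp_{\tilde y}$, then all the $v'_i$ are tangent to $\fp_{\tilde y'}$.
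\end{proposition}

\begin{proof}
Take $\xi$, $y'$, $O$ and $g$ as in Proposition~\ref{constant}. We first construct the fields, without reference to $Z$.

Let $u$ be a local parameter at $y$, and let $E$ be an algebraic closure of $\K((u))$. Extend the expansion at $y$ to an embedding $E_0\subset E$. Extend $d/du$ to a derivation $\partial$ of $E$, and let $\partial$ act on $E[[z]]$ through the coefficients.

Let $T_yv_i$ be the vertical field obtained by applying $T_y$ to the coefficients of $v_i$. Then $(T_yv_i)(T_yh)=T_y(v_ih)$. Define vertical fields $w_1,\dots,w_r$ over $E$ by
\[
w_i\circ g^*=g^*\circ T_yv_i.
\]
Next put $\epsilon=g^*\circ\iota_\eta:\K[U]\to E[[z]]$, so that $\epsilon(c)=c(\eta)+g$. Since $g$ has invertible linear part, there is a unique continuous $E$-derivation $w_{r+1}$ of $E[[z]]$ which agrees with $\partial$ on the components of $\epsilon(c)$. It is vertical, because $t_1$ and $t_2$ are constant on $Y$. As $c$ is \'etale,
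\begin{equation}\label{derivative}
w_{r+1}\circ\epsilon=\partial\circ\epsilon.
\end{equation}
The linear part of $g$ sends the values of $w_1,\dots,w_{r+1}$ to $v_1(a(u)),\dots,v_r(a(u))$ and $a'(u)$. These vectors are independent at $u=0$. So the values of the $w_i$ are independent over $E$.

For a $\K$-linear map $\lambda:E\to\K$, apply $\lambda$ to all coefficients to get a vertical field $\lambda w_i$ over $\K$. The vector $w_i(0)$ lies in the $E$-span of the vectors $(\lambda w_i)(0)$. Hence we can choose fields $w'_1,\dots,w'_{r+1}$ of the form $\lambda w_i$ whose values are independent. Let $g_0\in\Gamma(\K)$ be the reduction of $g$ at $y'$, and define $v'_i$ by
\[
g_0^*\circ v'_i=w'_i\circ g_0^*.
\]
These are vertical fields with independent values.

Now let $Z$ and a lift of $Y$ be given, with all the $v_i$ tangent to $\fp_{\tilde y}$. By Proposition~\ref{constant}, $g^*\fp_{\tilde\eta}$ is a minimal prime of $I_\xi(Z)E_0[[z]]$. So
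\begin{equation}\label{branch}
g^*\fp_{\tilde\eta}=\fq\,E_0[[z]]
\end{equation}
for a minimal prime $\fq$ of $I_\xi(Z)$. This equality persists over every algebraically closed extension of $E_0$.

For $h\in I_Z$, Lemma~\ref{taylor} gives
\[
(T_yv_i)(\iota_\eta h)=T_y(v_i(\iota_yh))\in T_y(\fp_{\tilde y})\subset\fp_{\tilde\eta}.
\]
Thus $T_yv_i$ is tangent to $\fp_{\tilde\eta}$, and $w_i$ is tangent to $\fq E[[z]]$ for $i\le r$. The set $\epsilon(I_Z)$ generates $I_\xi(Z)E[[z]]$. This ideal is preserved by $\partial$, since it has generators with coefficients in $\K$. By \eqref{derivative}, $w_{r+1}$ is also tangent to $\fq E[[z]]$.

The coefficientwise map $\lambda:E[[z]]\to\K[[z]]$ is $\K[[z]]$-linear, so it sends $\fq E[[z]]$ into $\fq$. For $h\in\fq$ we get $(\lambda w_i)(h)=\lambda(w_ih)\in\fq$. So all the $w'_i$ are tangent to $\fq$.

It remains to show that $g_0^*\fp_{\tilde y'}=\fq$. Let $u'$ be a local parameter at $y'$. Extend $O\subset\K[[u']]$ to an embedding of $E_0$ in an algebraic closure $E'$ of $\K((u'))$. Let $h\in\fp_{\tilde y'}$. By Lemma~\ref{taylor} at $y'$ and \eqref{branch},
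\[
g^*T_{y'}h\in\K[[u']][[z]]\cap\fq E'[[z]].
\]
Apply a $\K$-linear map $E'\to\K$ which extends evaluation at $u'=0$. This gives $g_0^*h\in\fq$. So $g_0^*\fp_{\tilde y'}\subset\fq$. Both are primes of dimension $\dim Z$, and hence they are equal.
\end{proof}

\section{Surfaces with Zariski dense orbits}\label{surfaces}

\begin{theorem}\label{family}
Let $k$ be a countable algebraically closed field of characteristic $0$. Let $f$ be a dominant rational self-map of a $k$-variety $\cX$ of dimension $n+2$, with $n\ge1$. Let $t_1,t_2\in k(\cX)$ be algebraically independent and invariant under $f$. Suppose that there is a dense open set $U$, on which $f$, $t_1$ and $t_2$ are regular, such that no subvariety which is periodic in $U$ and on which $t_1,t_2$ are constant is fibered.

Then there are a surface $S$ and a morphism $\phi:S\to U$, both over $k$, such that $(t_1,t_2)\circ\phi$ is dominant and the image of the generic point of $S$ has a well-defined orbit which is Zariski dense in $\cX$.
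\end{theorem}

\begin{proof}
Shrinking $U$ preserves the hypothesis. So we may assume that $U$ is smooth and affine, with an \'etale map $c$ as in Section~\ref{frames}. Fix $\Omega$ as in Proposition~\ref{disc}. Let $Y$ be a closed smooth curve over $k$ which meets $\Omega$ and on which $t_1,t_2$ are constant. By Lemma~\ref{stable} and Proposition~\ref{disc}(i), $\langle Y\rangle$ is periodic in $U$, and $t_1,t_2$ are constant on it. So every such curve is admissible.

\smallskip
\emph{The chain.}
Since $k$ is dense in $\K$ and $c$ is \'etale, there is a point $y_0\in U(k)\cap\Omega$. We attach the empty set of fields to it.

Suppose that $1\le i\le n$, and that we have a point $y_{i-1}\in U(k)\cap\Omega$ together with $i-1$ vertical fields whose values are independent. One of the first $n$ coordinate directions lies outside the span of these values. Let $\Lambda_i$ be the line through $c(y_{i-1})$ in that direction. Let $Y_i$ be the connected component of $c^{-1}(\Lambda_i)$ through $y_{i-1}$. It is admissible, and $Y_i(k)\cap\Omega$ is infinite. Proposition~\ref{step} gives a point $y_i\in Y_i(k)\cap\Omega$, with $c(y_i)\ne c(y_{i-1})$, together with $i$ vertical fields whose values are independent.

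After $n$ steps we have fields $v_1,\dots,v_n$ attached to $y_n$. They form a basis of the $\K[[z]]$-module of vertical fields.

\smallskip
\emph{The surface.}
Take lines $\ell_1,\dots,\ell_n$ in $\bA^2_k$, no two parallel and no three concurrent. Let $q_i=\ell_i\cap\ell_{i+1}$ for $1\le i<n$. Choose distinct points $q_0\in\ell_1$ and $q_n\in\ell_n$ lying on no other line. Let $A\subset\bA^2$ be an affine open set which contains all the $q_i$ and no other intersection point of the lines.

The affine isomorphisms $\ell_i\to\Lambda_i$ which send $q_{i-1},q_i$ to $c(y_{i-1}),c(y_i)$ glue to a morphism from the nodal curve $A\cap\bigcup_i\ell_i$ to $\bA^{n+2}$. We extend it to a morphism $\psi:A\to\bA^{n+2}$. The first $n$ coordinates are extended arbitrarily. For the last two we take
\[
t_1(y_0)+H\qquad\text{and}\qquad t_2(y_0)+Hs,
\]
where $H$ is an equation of $\bigcup_i\ell_i$, and $s$ is a linear function algebraically independent of $H$.

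The fiber product $A\times_{\bA^{n+2}}U$ is \'etale over $A$. It contains the points $s_i=(q_i,y_i)$. For each $i$ it also contains a copy of an open subset of $Y_i$, which joins $s_{i-1}$ to $s_i$. So all these curves lie in one connected component $S$, which is a smooth surface. Let $\phi:S\to U$ be the projection. By construction $(t_1,t_2)\circ\phi$ is dominant.

\smallskip
\emph{Density.}
Let $Z$ be the smallest stable set containing $\phi(S)$. It is irreducible by Lemma~\ref{stable}(d). The proper subset $\Sing Z$ is stable, so it does not contain $\phi(S)$. Since $S$ is normal, $\phi$ lifts to a morphism $\tilde\phi:S_\K\to\widetilde Z$. This lifts an open subset of each $Y_i$, and the lift extends to $Y_i$ because $\widetilde Z\to Z$ is finite. The lifts of $Y_i$ and $Y_{i+1}$ both send $y_i$ to $\tilde\phi(s_i)$.

We may therefore apply the conclusion of Proposition~\ref{step} to $Y_1,\dots,Y_n$ in turn. We find that $v_1,\dots,v_n$ are tangent to the branch $\fp$ at $\tilde\phi(s_n)$. Hence so are $\partial/\partial z_1,\dots,\partial/\partial z_n$.

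Suppose that $\fp\ne0$, and write $z'=(z_1,\dots,z_n)$. After differentiating with respect to $z'$, we find $h\in\fp$ such that $h_0=h(0,z_{n+1},z_{n+2})$ is nonzero. Ideals of $\K[[z]]$ are closed, so Taylor's formula gives
\[
h_0=\sum_\alpha\frac{(-z')^\alpha}{\alpha!}\,\frac{\partial^{|\alpha|}h}{\partial z'^{\alpha}}\in\fp.
\]
Thus $h_0$ pulls back to zero in $\widehat\cO_{S_\K,s_n}$. The Jacobian determinant of $(t_1,t_2)\circ\phi$ is a nonzero element of this domain. By the chain rule, both partial derivatives of $h_0$ also pull back to zero. Repeating this, we reach a series with nonzero constant term which pulls back to zero, and this is absurd.

So $\fp=0$ and $Z=U_\K$. The theorem follows from Lemma~\ref{stable}(d) and Proposition~\ref{disc}(i).
\end{proof}

We record how the theorem produces points. Let $K$ be an algebraic closure of $k(t_1,t_2)$, and let $K_0\subset K$ be a finite extension of $k(t_1,t_2)$. Let $B$ be a surface with function field $K_0$. Suppose that $\cX\to B$ is a model of a geometrically integral $K_0$-variety $X$, and that $f$ is a map over $B$. Then $\phi$ makes $k(S)$ a finite extension of $K_0$. Embedding $k(S)$ in $K$ over $K_0$, we obtain a point $x\in X(K)$. Its orbit is well defined and lies in no proper closed subset defined over $K_0$. A proper closed subset of $X_K$ has finitely many conjugates over $K_0$, and their union is again proper. Hence
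\begin{equation}\label{point}
\text{the orbit of $x$ is Zariski dense in $X_K$.}
\end{equation}
Density is preserved under any further extension of $K$.

\begin{proof}[Proof of Theorem~\ref{criterion}]
We may assume that $\dim X\ge1$. The data $X$, $f$ and $U$ descend to a countable algebraically closed subfield of $k$, and the hypothesis holds over that subfield. So we may assume that $k$ is countable. Apply Theorem~\ref{family} to $f\times\mathrm{id}$ on $X\times\bA^2$, with the open set $U\times\bA^2$. The closure of the image of $S$ in $X$ is the required subvariety. The second assertion follows from \eqref{point}.
\end{proof}

\section{Cohomologically hyperbolic maps}\label{hyperbolic}

We recall three facts. Intersection numbers are computed on sufficiently high projective birational models.

The first is Siu's inequality. If $D$ and $P$ are nef classes on an $n$-dimensional variety and $P^n>n\,D\cdot P^{n-1}$, then $P-D$ is big.

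The second is its version in higher codimension, due to Dang \cite{Dang}. We use the form in \cite[Theorem~2.2]{Xie-rec}: for nef classes $D,M,H_1,\dots,H_{n-j}$,
\begin{equation}\label{siu}
(M^n)\,(D^j\cdot H_1\cdots H_{n-j})\le\binom nj\,(D^j\cdot M^{n-j})\,(M^j\cdot H_1\cdots H_{n-j}).
\end{equation}

The third is the product formula of Dinh and Nguy\^en \cite{DN} (see also \cite{Dang}). Let $h$ be a dominant rational self-map of a projective variety $W$ of dimension $e$, and let $L$ be ample. Suppose that $h$ preserves a nonconstant function $\varphi:W\dra\bP^1$, and let $F$ be the class of a fiber. For $0\le j\le e-1$ the limit
\[
\lambda_j(h|\varphi)=\lim_{l\to\infty}\bigl((h^{l*}L)^j\cdot L^{e-1-j}\cdot F\bigr)^{1/l}
\]
exists, and $\lambda_j(h)=\max\{\lambda_{j-1}(h|\varphi),\lambda_j(h|\varphi)\}$ for $0\le j\le e$, where terms out of range are omitted. In particular,
\begin{equation}\label{product}
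\max_j\lambda_j(h)=\max_j\lambda_j(h|\varphi).
\end{equation}

\begin{proposition}\label{nofibered}
Let $k$ be algebraically closed of characteristic $0$. Let $\cX\to B$ be a dominant morphism of $k$-varieties whose generic fiber $X$ is geometrically integral; here $B$ may be a point. Let $f$ be a dominant rational self-map of $\cX$ over $B$ which is cohomologically hyperbolic on $X$. Then there is a dense open set $U\subset\cX$ such that no subvariety which is periodic in $U$ and lies over a closed point of $B$ is fibered.
\end{proposition}

\begin{proof}
We may change $\cX$ birationally and shrink $B$. So we assume that $\cX$ is normal and projective over $B$, with a relatively very ample line bundle $\cL$. Let $n=\dim X$, and write $L_j=(f^j)^*\cL$.

We first work on $X$, following \cite{Xie-rec}. Put $\deg_j(f^N)=L_N^j\cdot L_0^{n-j}$. Apply \eqref{siu} with $D=L_{2N}$ and $M=L_N$. By the projection formula,
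\[
L_{2N}^j\cdot L_N\cdot L_0^{n-1-j}\le\binom nj\frac{\deg_j(f^N)\,\deg_{j+1}(f^N)}{L_0^n}\qquad(0\le j\le n-1).
\]
Let $\lambda_u(f)$ be the largest dynamical degree. Then $(L_0+L_{2N})^n\ge\deg_u(f^{2N})$. By hyperbolicity, $\lambda_j(f)\lambda_{j+1}(f)<\lambda_u(f)^2$ for every $j$. Hence
\[
\frac{L_N\cdot(L_0+L_{2N})^{n-1}}{(L_0+L_{2N})^n}\longrightarrow0\qquad\text{as }N\to\infty.
\]
By Siu's inequality we can fix $N$ such that $L_0+L_{2N}-4L_N$ is big on $X$.

After shrinking $B$, there is then a projective birational morphism $\mu:\cX'\to\cX$ with the following properties. The maps $f^N\circ\mu$ and $f^{2N}\circ\mu$ are morphisms, and a positive multiple of $L_0+L_{2N}-4L_N$ is linearly equivalent on $\cX'$ to an effective Cartier divisor $\Theta$. Let $U$ be a dense open set on which $f$ is regular, over which $\mu$ is an isomorphism, and which is disjoint from $\mu(\Theta)$.

Let $W$ be a closed subvariety of a fiber, periodic in $U$, of dimension $e$. Suppose that $f^m$ fixes $W$ and preserves a nonconstant function $\varphi$ on it. Let $F$ be the class of a fiber of $\varphi$. From now on $L_j$ denotes the pullback of $\cL$ by $f^j|_W$, which is a nef class on a model of $W$.

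Each map $f^{jN}|_W$ lifts to a rational map to $\cX'$ whose image is not contained in $\Theta$. Pulling back $\Theta$, we see that a positive multiple of $L_{jN}+L_{(j+2)N}-4L_{(j+1)N}$ is effective for every $j\ge0$. Let $l$ be a positive multiple of $m$, and set
\[
P=L_0+L_{2lN},\qquad d_j=L_{jN}\cdot P^{e-1}\ge0.
\]
Then $4d_j\le d_{j-1}+d_{j+1}$ for $j\ge1$. One of $d_{l-1},d_{l+1}$ is therefore at least $2d_l$, and the sequence continues to at least double at each step in that direction. So
\[
d_l\le2^{-l}\max\{d_0,d_{2l}\}\le2^{-l}P^e.
\]

Write $\varphi$ as a quotient of two sections of $\cL^{b}|_W$, for some $b\ge1$. Then $bL_0-F$ is effective. The map $f^{lN}|_W$ is dominant and preserves $\varphi$, so $bL_{lN}-F$ is effective too. Thus
\begin{equation}\label{small}
F\cdot P^{e-1}\le b\,d_l\le b\,2^{-l}P^e,
\end{equation}
where $b$ does not depend on $l$.

Let $h=f^m|_W$. Expand the powers of $P$, raise \eqref{small} to the power $m/(2lN)$, and let $l\to\infty$. We obtain
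\[
\max_j\lambda_j(h|\varphi)\le2^{-m/(2N)}\max_j\lambda_j(h).
\]
This contradicts \eqref{product}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surface}]
Apply Proposition~\ref{nofibered} with $B$ a point, and then Theorem~\ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The pair $(X,f)$ descends to an algebraically closed subfield of $K$ whose transcendence degree over $\Q$ is finite and at least $2$. We replace $K$ by this subfield, which does not change the dynamical degrees. Then $K$ is an algebraic closure of $k(t_1,t_2)$, for some countable algebraically closed field $k$ and some $t_1,t_2$ algebraically independent over $k$.

The pair $(X,f)$ is defined over a finite extension $K_0$ of $k(t_1,t_2)$. Choose a model $\cX\to B$, where $B$ is a surface with function field $K_0$ and $(t_1,t_2):B\to\bA^2$ is \'etale. A subvariety of $\cX$ on which $t_1,t_2$ are constant lies over a closed point of $B$. So Proposition~\ref{nofibered} gives the hypothesis of Theorem~\ref{family}, and the result follows from \eqref{point}.
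\end{proof}

\section{Other questions}\label{questions}

The hypothesis of Theorem~\ref{criterion} enters the proof only through the admissibility of the curves $Y_i$. Those curves could be replaced by any smooth curves with the same initial points and tangent directions. So the proof would cover an arbitrary map as in Conjecture~\ref{conj} if the following question had a positive answer.

\begin{question}
Suppose that $f$ is defined over $\Qbar$ and preserves no nonconstant rational function. Given an algebraic point of $\Omega$ and an algebraic tangent direction there, is there a curve over $\Qbar$, through that point in that direction, whose orbit closure has no nonconstant invariant function?
\end{question}

The second dimension of $S$ is used to hold the chain together on the normalization of $Z$. A curve over a number field has models of dimension $2$, whose special fibers can contain a prescribed chain. This suggests the next question. Our proof does not answer it, since it uses derivations in characteristic $0$ along the chain.

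\begin{question}
Does every cohomologically hyperbolic map over $\Qbar$ admit a curve over $\Qbar$ with Zariski dense orbit?
\end{question}

A point over a number field offers no room for such a chain, and the case $K=\Qbar$ of Conjecture~\ref{conj} seems to need a further idea.

\end{document}
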